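\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\begin{document}
\title{Minimal sections of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among the hyperplanes at a given distance, at most $1/2$, from the center of $[0,1]^d$, which ones cut the smallest section? Vitali Milman conjectured that they are orthogonal to a diagonal or a sub-diagonal of the hypercube. This conjecture is proven here in every dimension and at every distance, and the minimal volume is computed. The only sub-diagonal orders that occur are $1$, $2$, and $d$, except in dimension $4$ where order $3$ occurs as well.
\end{abstract}
\maketitle

\section{Introduction}

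Fix a non-negative number $t$ and let $H$ range over the hyperplanes of $\mathbb{R}^d$ at distance $t/2$ from the center of the hypercube $[0,1]^d$. Denote by $V$ the $(d-1)$-dimensional volume of $H\cap[0,1]^d$. When $t=0$, Hugo Hadwiger \cite{Had} and Douglas Hensley \cite{Hen} showed that $V$ is minimal when $H$ is parallel to a facet, and Keith Ball \cite{Ball} that it is maximal when $H$ is orthogonal to an order $2$ sub-diagonal. An \emph{order $n$ sub-diagonal} is a segment through the center that is parallel to a diagonal of an $n$-dimensional face. Those of order $d$ are the diagonals of the hypercube.

Vitali Milman asked whether these directions remain the extremal ones when $t$ is positive \cite{KK}. For maximal sections, the answer is positive near the vertices \cite{MSZZ,PouS} and negative on several intervals of smaller values of $t$ \cite{PouD}. For minimal sections, the question only arises when $t\le1$, since $H$ can otherwise miss the hypercube. Milman's conjecture, as stated in \cite{PouD}, is that $V$ is then minimal only when $H$ is orthogonal to a diagonal or a sub-diagonal.

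Hermann K\"onig and Alexander Koldobsky \cite{KK} settled dimensions $2$ and $3$. In higher dimensions, Lionel Pournin gave a criterion for local extremality at the diagonals \cite{PouL}. He later showed that they are strict local minima when $0.472\le t\le1$, and compared the sections orthogonal to sub-diagonals of different orders \cite{PouD}. Marie-Charlotte Brandenburg, Jes\'us De Loera, Yu Luo, and Chiara Meroni \cite{BDLM} conjectured the value of the minimum in dimension $4$ on the basis of computations. The main result of this article is Milman's conjecture in full.

\begin{thm}\label{main}
If $d\ge2$ and $0\le t\le1$, then $V$ is minimal only when $H$ is orthogonal to a diagonal or a sub-diagonal of $[0,1]^d$.
\end{thm}

When $H$ is orthogonal to an order $n$ sub-diagonal, $V$ is equal to
$$
I_n(t)=\frac{\sqrt n}{2^{n-1}(n-1)!}\sum_{j=0}^n(-1)^j\binom nj\bigl(n-2j-t\sqrt n\bigr)_+^{n-1},
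$$
where $y_+=\max\{y,0\}$. On $[0,1]$, this means that $I_1(t)=1$ and $I_2(t)=\sqrt2-t$.

\begin{thm}\label{value}
If $d\ge2$ and $0\le t\le1$, then the minimum of $V$ is $\min\{I_1(t),I_2(t),I_d(t)\}$ when $d\ne4$, and $\min\{I_1(t),I_2(t),I_3(t),I_4(t)\}$ when $d=4$.
\end{thm}

The case $d=4$ is the minimum conjectured in \cite{BDLM}. Hermann K\"onig and Mark Rudelson \cite{KR} proved that $V\ge1/17$ whenever $t\le1$ (see also \cite{MTW}). Letting $d$ go to infinity shows that the best constant is $\sqrt{6/(\pi e^3)}$.

\begin{cor}\label{free}
If $0\le t\le1$, then the infimum of $V$ over all $H$ and all $d$ is
$$
\min\Bigl\{1,\ \sqrt2-t,\ \sqrt{6/\pi}\,e^{-3t^2/2}\Bigr\}.
$$
\end{cor}

The proof rotates two unequal coordinates of the unit normal vector of $H$. A symmetric function that is affine in each squared coordinate is constant along such a rotation as soon as it is stationary at one point. This is how Wassily Hoeffding \cite{Hoe} located the extrema of such functions. The volume $V$ is not of this kind, but it nearly is. It will be shown that, at a stationary point, merging two suitable coordinates changes $V$ by less than $I_{d-1}(t)-I_d(t)$ when $d\ge7$. This allows for an induction on $d$. In lower dimensions, the derivative along the rotation is a finite difference of an explicit kernel, whose sign can be determined.

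The rotations are described in Section \ref{s2}. The gaps between consecutive diagonal sections are estimated in Section \ref{s3}, and normal vectors with a large coordinate are dealt with in Section \ref{s4}. Section \ref{s5} is devoted to dimensions at most $6$. Section \ref{s6} contains the induction and the proofs of the above statements. The only numerical inputs are evaluations of explicit functions of one variable. Tabulated values are correct to one unit in the last place.

\section{Section volumes along a rotation}\label{s2}

Let $U,U_1,U_2,\dots$ be independent random variables, uniform on $[-1,1]$. By symmetry, the unit normal vector $a$ of $H$ can be assumed to satisfy $a_1\ge\dots\ge a_d\ge0$. It is called \emph{diagonal of order $n$} when it has exactly $n$ non-zero coordinates, all equal. The density $f_a$ of $\sum a_iU_i$ is even and log-concave, and $V=2f_a(t)$. Denote
$$
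D_n=I_n/2,\qquad t_1=\sqrt2-1,\qquad t_2=1/\sqrt3,\qquad \sinc z=(\sin z)/z.
$$
When $a_2>0$, Fourier inversion gives
\begin{equation}\label{fourier}
f_a(t)=\frac1\pi\int_0^\infty\prod_{i=1}^d\sinc(a_iu)\cos(tu)\,du.
\end{equation}

Two known bounds will be used, due respectively to Ball \cite{Ball} and to Xinjie He, Tomasz Tkocz, and Katarzyna Wyczesany \cite[Theorem 1]{HTW}. For every unit vector $a$ and every $y>0$,
\begin{equation}\label{known}
f_a\le\frac1{\sqrt2}\qquad\text{and}\qquad
\P\Bigl(\sum a_iU_i>y\Bigr)\le T(y):=\frac{1.346}{\sqrt{2\pi}}\int_{y\sqrt3}^\infty e^{-z^2/2}dz.
\end{equation}

As in \cite{KK,HTW}, view $U_i$ as the first coordinate of a uniform point $\xi_i$ of the unit sphere of $\mathbb{R}^3$. Then $\sum a_iU_i$ has the law of $RU$, where $R=\|\sum a_i\xi_i\|\le\sum a_i$. Now single out two coordinates $A>B>0$ of $a$ and denote
$$
p=A+B,\qquad q=A-B,\qquad s=A^2+B^2,\qquad w=2AB.
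$$
Let $X$ be the sum of the remaining terms $a_iU_i$, assumed non-zero. Rotating the pair $(A,B)$ changes $w$ and preserves $s$. Write $F(w)$ for the resulting value of $f_a(t)$, and $G(y)$ for the density of $\sqrt y\,U+X$ at $t$. Since $\|A\xi_1+B\xi_2\|^2$ is uniform on $[q^2,p^2]$,
\begin{equation}\label{rot}
F(w)=\frac1{2w}\int_{s-w}^{s+w}G(y)\,dy\qquad\text{and}\qquad F'(w)=\frac{G(p^2)+G(q^2)-2F(w)}{2w}.
\end{equation}

Consider the even function $\varphi$ defined for $y\ge0$ by
$$
\varphi(y)=\frac{(p-y)_+^4}{24p}+\frac{(q-y)_+^4}{24q}-\frac{(p-y)_+^5-(q-y)_+^5}{30(p^2-q^2)}.
$$
It is of class $C^3$ on $\mathbb{R}$. Moreover, $\varphi^{(4)}/2$ is the sum of the densities of $pU$ and $qU$ minus twice that of $AU_1+BU_2$. Hence,
\begin{equation}\label{der}
F'(w)=\frac1{4w}\E\,\varphi^{(4)}(t-X).
\end{equation}
The odd function $g=-\varphi'$ vanishes beyond $p$ and satisfies
\begin{equation}\label{g}
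g(y)=\begin{cases}
\dfrac{(p-q)^2}{6pq(p+q)}\,y(pq-y^2)&\text{if }0\le y\le q,\\[3mm]
\dfrac{(p-y)^3(py-q^2)}{6p(p^2-q^2)}&\text{if }q\le y\le p.
\end{cases}
\end{equation}
Its derivative has a unique zero $m$ in $(0,p)$. If $B\le A/2$, then $m=\sqrt{pq/3}\le A-B$. If $B\ge A/2$, then $m=(A^2-AB+B^2)/p\le A/2$. In both cases,
\begin{equation}\label{m}
0.46A<m\le A-B/2.
\end{equation}

\begin{lem}\label{kernel}
The function $g(y)/y$ has a negative derivative on $(0,p)$, and $\varphi'''$ is positive on $(0,0.82A]$. If $0\le y<y'$ and either $y<m$ or $y+y'\le p$, then $g'(y)>g'(y')$.
\end{lem}
\begin{proof}
Let $y_0=s/p$, so that $y_0>q$, $y_0\ge p/2$, and $y_0>0.82A$. The function $\varphi'''=-g''$ is a positive multiple of $y$ on $[0,q]$ and of $(p-y)(y_0-y)$ on $[q,p]$. Thus $g'$ decreases on $[0,y_0]$ and then increases to $0$. The function $yg'-g$ has derivative $yg''$ and vanishes at $0$ and $p$, so it is negative in between. This proves the first sentence.

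The last assertion is now clear if $y<m$ or $y'\le y_0$. Otherwise, $\bar y=\max\{y,q\}$ satisfies $\bar y+y'\le\max\{p,p+q-m\}\le2y_0$. Hence $\varphi'''$ is strictly convex on $[\bar y,y']$ and non-negative at the midpoint of that interval. As it is also positive on $[y,\bar y)$, its integral over $[y,y']$ is positive.
\end{proof}

The next lemma is an instance of the majorization inequalities of \cite{LO,ENT}.

\begin{lem}\label{schur}
If $x\ge0$, then $\E(\sum_{i=1}^kb_iU_i-x)_+^2$ does not decrease when all the $b_i$ are replaced by their quadratic mean.
\end{lem}
\begin{proof}
Rotate two of the coefficients. As in \eqref{der}, and after three integrations by parts, the derivative with respect to $w$ is $\E g(x-X)/(2w)$. This is non-negative because a convolution of even unimodal functions is unimodal. It remains to equalize pairs repeatedly.
\end{proof}

Several inequalities in one variable will be checked by the following \emph{interpolation rule}. If $h''\le M$ on an interval of length $l$, where $M\ge0$, then $h$ is at least the smaller of its values at the endpoints minus $Ml^2/8$.

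\section{The diagonals of the hypercube}\label{s3}

For $0\le z<\pi$ and $y=z^2/\pi^2$, Euler's product gives $-\log\sinc z=\sum_{k\ge1}\zeta(2k)y^k/k$. Comparing power series, one obtains
\begin{equation}\label{sinc}
(1-y^2)e^{-z^2/6}\le\sinc z\le(1-z^2/15)^{5/2}\le e^{-z^2/6}.
\end{equation}
When $z\ge\pi$, one has $-0.2173\le\sinc z\le0.1284$. The integral of $\sinc^4$ over $[\pi,\infty)$ is $\frac\pi3-\frac43\mathrm{Si}(4\pi)+\frac23\mathrm{Si}(2\pi)<0.0031$. Therefore, for $k\ge4$,
\begin{equation}\label{tau}
\tau_k:=\int_\pi^\infty|\sinc z|^kdz\le0.0031\cdot0.2173^{k-4}.
\end{equation}

The monotonicity of $D_n$ in $n$ is studied in \cite{BFG,PouD}. A quantitative form is needed here. Denote
$$
\eta_7=0.00097\qquad\text{and}\qquad\eta_n=\frac{0.021}{(n-2)^2}\quad\text{when }n\ge8.
$$
Note that $\sum_{n\ge7}\eta_n<0.0048$.

\begin{prop}\label{gap}
On $[t_2,1]$, one has $D_{n-1}\ge D_n+\eta_n$ for every $n\ge7$. Moreover, $D_5>D_6$ and
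$$
\min\{D_3,D_4\}>\max\{D_5+0.0015,\ D_6+0.0032\}.
$$
\end{prop}
\begin{proof}
Consider the power series
$$
Q(y)=\sum_{j\ge0}\frac{2\zeta(2j+4)}{(j+2)\zeta(4)}y^j\qquad\text{and}\qquad P(y)=(yQ(y))'.
$$
Comparing coefficients shows that $(1+y/4)/(1-y)\le P(y)\le(1-y)^{-1.26}$ on $[0,1)$.

For $0<\varepsilon\le1/6$, put $y=\varepsilon u^2/\pi^2$ and $L=\varepsilon u^4/180$. Let $\psi_\varepsilon(u)=\sinc(\sqrt\varepsilon u)^{1/\varepsilon}=e^{-u^2/6-LQ}$ and $\Theta=Pe^{-LQ}$ when $y<1$, and let both vanish otherwise. With $W(u)=u^4e^{-u^2/6}$, one has $-\partial\psi_\varepsilon/\partial\varepsilon=W\Theta/180$. By \eqref{fourier},
\begin{equation}\label{diff}
D_{n-1}(t)-D_n(t)=-\frac1{180\pi}\int_{1/n}^{1/(n-1)}\!\!\int_0^\infty W\Theta\cos(tu)\,du\,d\varepsilon+r_{n-1}(t)-r_n(t),
\end{equation}
where $|r_k|\le\sqrt k\,\tau_k/\pi$ and $|r_k''|\le k^{3/2}\tau_{k-2}/\pi$.

Now $\Theta\le(1-y)^{1/\varepsilon-1.26}e^{y/\varepsilon}$, and the right-hand side is largest at $y=1.26\varepsilon$. This gives $\Theta\le1.16$, as well as the second inequality in
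\begin{equation}\label{theta}
1+\frac{\pi^2y}{12}-L\le\Theta\le1+0.9\varepsilon\qquad(\varepsilon\le1/9).
\end{equation}
The left-hand side of \eqref{theta} is negative when $y\ge0.55$, so assume that $y\le0.55$. Observe that $Q\Theta\ge1+\log(PQ)-LQ$ and $\log Q\ge Q-1-(Q-1)^2/2$. It thus suffices to check that
$$
\frac{\log P}y\ge\frac{\pi^2Q}{12}+\frac{(Q-1)^2}{2y}.
$$
The right-hand side is convex and $Q(0.55)<1.601$, so it is at most $0.823+1.5y$. The left-hand side is at least $1.25+0.46y+0.33y^2+0.25y^3+0.2y^4$, which is larger on $[0,0.55]$. This proves \eqref{theta}.

Let $M=\int_0^\infty W=58.61\ldots$ The integrals of $u^2W$ and $u^4W$ are $15M$ and $315M$, and
\begin{equation}\label{herm}
-\int_0^\infty W\cos(tu)\,du=M(6t^2-3t^4-1)e^{-3t^2/2}.
\end{equation}
On $[t_2,1]$, this is a log-concave function of $t^2$ and it is at least $0.404M$. By \eqref{theta},
$$
-\int_0^\infty W\Theta\cos(tu)\,du\ge0.404M(1+0.9\varepsilon)-\int_0^\infty W(1+0.9\varepsilon-\Theta)\,du\ge M(0.404-1.04\varepsilon).
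$$
When $n\ge10$, the mean of $\varepsilon$ in \eqref{diff} is at most $0.1056$. Using \eqref{tau}, one obtains
$$
n(n-1)(D_{n-1}-D_n)\ge0.0304-0.0003>n(n-1)\eta_n.
$$

The other inequalities follow from Table \ref{tab} and the interpolation rule. When $7\le n\le9$, \eqref{diff} and $\Theta\le1.16$ give $|D_{n-1}''-D_n''|\le0.07$. For the lower orders, the polynomial expressions show that $D_5''$ and $D_6''$ are at least $-0.17$. They also show that $D_3''-D_n''\le0.82$ and $D_4''-D_n''\le0.2$ when $n\in\{5,6\}$, and that $D_5''-D_6''\le0.2$.
\end{proof}

\begin{table}[ht]
\begin{tabular}{c|ccccccc}
$t$&$D_3$&$D_4$&$D_5$&$D_6$&$D_7$&$D_8$&$D_9$\\\hline
$t_2$&43301&42956&42682&42593&42492&42423&42367\\
0.60&41619&41467&41141&41034&40921&40842&40779\\
0.65&38024&38148&37735&37586\\
0.70&34591&34817&34355&34166&34016&33904&33817\\
0.75&31321&31510&31040&30816\\
0.80&28212&28267&27825&27575&27415&27289&27194\\
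0.85&25267&25123&24740&24478\\
0.90&22483&22117&21810&21550&21395&21276&21185\\
0.95&19862&19285&19056&18813\\
1&17404&16667&16496&16281&16144&16046&15971
\end{tabular}
\medskip
\caption{The values of $10^5D_n(t)$.}\label{tab}
\end{table}

\section{Normal vectors with a large coordinate}\label{s4}

In this section, $c=a_1<1$, $v=1-c^2$, and $Y=v^{-1/2}\sum_{i\ge2}a_iU_i$. One has
\begin{equation}\label{one}
2cf_a(t)=\P(-\alpha<Y<\beta),\qquad\text{where }\alpha=\frac{c-t}{\sqrt v}\text{ and }\beta=\frac{c+t}{\sqrt v}.
\end{equation}
As $Y$ is symmetric and unimodal, $f_a$ is concave on $[0,c]$. Moreover, by \eqref{known},
\begin{equation}\label{bdry}
f_a(c)\ge b(c):=\frac1{4c}-\frac1{2c}T\Bigl(\frac{2c}{\sqrt{1-c^2}}\Bigr).
\end{equation}
Set $b(1)=1/4$. Denote by $\ell$ the function whose logarithm is the tangent to $\log D_2$ at $t_2$:
$$
\ell(t)=D_2(t_2)\exp\frac{t_2-t}{\sqrt2-t_2}\ge D_2(t).
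$$
Note that $\ell(t_1)<0.51$. Note also that $D_2-D_3$ is concave and greater than $0.0018$ on $[0.65,1]$.

\begin{lem}\label{b}
One has $b>\ell$ on $[0.45,t_2]$, $b>D_2$ on $[0.45,0.67]$, and $b>D_2-0.001$ on $[0.67,1]$. Moreover, $b>\min\{D_6,D_2+0.0048\}$ on $[t_2,1]$.
\end{lem}
\begin{proof}
The term subtracted in \eqref{bdry} is a product of positive, decreasing, convex functions, and it is less than $0.001$ at $0.67$. Since $1/(4c)\ge D_2(c)$, the assertions on $[0.67,1]$ follow, using $D_2-0.001>D_3>D_6$. It also follows that $b''(c)\le1/(2c^3)$, so the interpolation rule applies to these values:
$$
\begin{array}{c|cccccccc}
c&0.45&0.5&t_2&0.592&0.6&0.62&0.65&0.67\\\hline
10^5b&49507&46938&42467&41608&41141&39986&38304&37225\\
10^5D_6&&&&41585&41034&39655&37586&36212
\end{array}
$$
It gives the first two assertions, together with $b>D_2+0.0048$ on $[t_2,0.592]$ and $b>D_6$ on $[0.592,0.67]$.
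\end{proof}

The following lemma refines a tangent line argument from \cite{HTW}, used there to recover part of a theorem of Franck Barthe and Alexander Koldobsky \cite{BK}.

\begin{lem}\label{tangent}
Let $0\le\alpha\le2/3$, $\beta>0$, and $\omega=2\alpha(\beta-1)_+(\beta+2)$. Then
$$
\P(-\alpha<Y<\beta)\ge\frac{1+\alpha}2-(1-\omega)_+T(\beta),
$$
and this is strict if $\omega>1$ and $Y$ is not uniform. The last term can be omitted when $0.0269\le\alpha\le1/4$ and $\beta\ge1.778$.
\end{lem}
\begin{proof}
Write $Y=RU$, where $\E R^2=1$. The probability is equal to
$$
\frac12+\E\frac{\min\{R,\alpha\}}{2R}-\E\frac{(R-\beta)_+}{2R},
$$
and the last expectation is $\P(Y>\beta)$. Let $\Pi=(3-R^2)/2$, so that $\E\Pi=1$. The difference $\min\{R,\alpha\}/(2R)-\alpha\Pi/2$ is non-negative when $R<\alpha$. When $R\ge\alpha$, it is $\alpha\Xi/(4R)$, where
$$
\Xi=(R-1)^2(R+2)\ge4(\beta-1)_+(\beta+2)(R-\beta)_+.
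$$
The first assertion and its strict form follow.

For the last assertion, let $e_k$ be the elementary symmetric polynomials of the squared coefficients of $Y$. Expanding $R^2$ gives $\E(R^2-1)^2=4e_2/3$ and $\E(R^2-1)^3=16e_3/3\le16e_2/9$. Therefore $\E\Pi\ge1$ still holds after $\frac14(R^2-1)^2(\frac73-R^2)$ is added to $\Pi$. The above difference remains non-negative when $R<\alpha\le1/4$, and $\Xi$ becomes
$$
\Xi=(R-1)^2\Bigl[R+2+\tfrac12R(R+1)^2\bigl(R^2-\tfrac73\bigr)\Bigr].
$$
The bracket is positive. When $R=1.778+h$ with $h\ge0$, expanding gives $\Xi\ge5.7+34h+85h^2\ge75h$. Hence $\alpha\Xi/2\ge(R-\beta)_+$, as required.
\end{proof}

The planar case will serve as a comparison. For $t\le1$ and $p=c+\sqrt v$,
\begin{equation}\label{plane}
\frac{1+\alpha}{4c}=\frac{p-t}{2(p^2-1)}\ge D_2(t).
\end{equation}
Indeed, the middle term decreases with $p$. Equality holds only if $c=1/\sqrt2$.

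\begin{prop}\label{large}
Assume that $a$ is not diagonal of order $1$ or $2$.
\begin{enumerate}
\item[(i)] If $c\le0.45$, then $f_a(t_1)>0.51$ and $f_a(0.45)>0.48$.
\item[(ii)] If $c\ge0.45$ and $t_1\le t\le c$, then $f_a(t)>D_2(t)$ when $t<0.65$, and $f_a(t)>D_3(t)$ otherwise.
\end{enumerate}
In particular, $f_a(t_1)>1/2$ and $f_a(0.45)>0.48$.
\end{prop}
\begin{proof}
Assume that $c\le0.45$, and let $\psi(u)$ be the product in \eqref{fourier}. When $u\le\pi/0.45$, \eqref{sinc} gives $0\le e^{-u^2/6}-\psi(u)\le0.45^2W(u)/\pi^4$. Moreover, $|\sinc z|\le z_0^{-z^2/z_0^2}$ whenever $0\le z\le z_0$ and $z_0\ge\pi$. Hence $|\psi(u)|\le(0.45u)^{-1/0.45^2}$ for larger $u$. It follows that
$$
f_a(t)\ge\sqrt{\frac3{2\pi}}e^{-3t^2/2}-\frac{0.45^2}{\pi^5}\int_0^\infty W\,\frac{1+\cos(tu)}2\,du-0.0021.
$$
By \eqref{herm}, the subtracted terms add up to less than $0.023$ at $t_1$ and at $0.45$. This proves (i).

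Now assume that $c\ge0.45$. It is first shown that $f_a(t_1)>1/2$, that is, that the probability in \eqref{one} exceeds $c$ when $t=t_1$. The quantity $\omega$ increases with $c$, and one has
$$
\begin{array}{c|cccccc}
c&0.45&0.54&0.58&0.61&0.64&0.664\\\hline
\text{lower bound on }\omega&0&0.125&0.288&0.475&0.737&1.01\\
10^5((1+\alpha)/2-c)&7004&3472&2176&1354&692&303\\
10^5T(\beta)&6306&3336&2323&1694&1177&842
\end{array}
$$
As a function of $c$, $T(\beta)$ is convex. The second derivative of $\alpha/2$ is at most $1.15$ on the first interval and $2.6$ on the others. On each interval, replace $\omega$ by its bound at the left endpoint. Lemma \ref{tangent} and the interpolation rule then settle the case $c\le0.664$. When $0.664\le c\le0.8$, one has $\omega>1$ and $\alpha<2/3$, so Lemma \ref{tangent} and \eqref{plane} apply. One of them is strict since $a$ is not diagonal of order $2$. When $c\ge0.8$, Gauss's inequality $\P(Y>y)\le2/(27y^2)$ suffices because
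$$
\tfrac2{27}(1+c)\bigl[(c-t_1)^{-2}+(c+t_1)^{-2}\bigr]<1.
$$

Recall that $f_a-D_2$ is concave on $[t_1,c]$. If $c\le0.67$, it is positive at both endpoints by Lemma \ref{b}, and (ii) follows. If $c\ge0.67$, it exceeds $-0.001$ at $c$, so it is enough to show that it is non-negative at $t=0.65$. At that point, $\alpha\ge0.0269$ and $\beta\ge1.778$, and $\omega>1$ as soon as $\alpha\ge1/4$. Lemma \ref{tangent} thus gives $f_a(t)\ge(1+\min\{\alpha,2/3\})/(4c)$. This is at least $D_2(t)$, by \eqref{plane} and because $5/12>D_2(0.65)$.
\end{proof}

When $c<t$, a first order condition of the kind used in \cite{KK,Amb} takes over.

\begin{lem}\label{crit}
Let $t\le1$ and let $a$ be a local minimizer of $f_a(t)$ on the unit sphere, with $c<t$. If $c\ge1/\sqrt2$, then $f_a(t)>D_3(t)$. If $c\ge2/3$, then $f_a(t)>D_5(t)$.
\end{lem}
\begin{proof}
Let $f_Y$ be the density of $Y$. Differentiating \eqref{one} with respect to $c$, with $Y$ fixed, gives
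\begin{equation}\label{lag}
f_a(t)=\frac{(1-tc)f_Y(\alpha)+(1+tc)f_Y(\beta)}{2v^{3/2}}\ge\frac{1-tc}{2v^{3/2}}f_Y(\alpha).
\end{equation}
The last fraction increases with $c$ on $[1/2,1)$, and $|\alpha|\le\sqrt{(1-c)/(1+c)}$. If $c\ge1/\sqrt2$, then $|\alpha|\le t_1$, so $f_Y(\alpha)\ge1/2$ by Proposition \ref{large}. Hence $f_a(t)\ge D_2(t)>D_3(t)>D_5(t)$.

Assume that $2/3\le c\le1/\sqrt2$. Then $|\alpha|\le0.45$, and $|\alpha|\le t_1$ if $t\le0.9$. By \eqref{lag}, $f_a(t)\ge0.603(1-2t/3)$ when $t\in[0.8,0.9]$, and $f_a(t)\ge0.579(1-2t/3)$ when $t\in[0.9,1]$. When $t\in[2/3,0.8]$, \eqref{known} and \eqref{one} give
$$
f_a(t)\ge\frac1{4c}-\frac{t-c}{2c\sqrt{2v}}-\frac{T(\beta)}{2c}\ge\frac1{4c}-0.7116(t-c)-0.001\ge0.8484-0.7116t.
$$
Each of these three affine functions exceeds $D_5$ at the endpoints of its interval, and $D_5$ is convex on $[2/3,1]$.
\end{proof}

\section{Low dimensional hypercubes}\label{s5}

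In this section, $t_2\le t\le1$. Denote by $K_d$ the set of the unit vectors of $\mathbb{R}^d$ whose coordinates belong to $[0,t]$. The function $a\mapsto f_a(t)$ is continuous on $K_d$. When $t=1$, this requires giving it its limit value $1/4$ at the coordinate vectors, which does not affect the minimum since $D_2(1)<1/4$.

Assume that $a_1<t$ and put $x=t-a_2>0$. Given $j\ge3$ such that $a_1>a_j>0$, take $(A,B)=(a_1,a_j)$. This is referred to as \emph{the pair $(1,j)$}. For positive numbers $y_1,\dots,y_k$ with $k\le4$, denote
\begin{equation}\label{S}
S(y_1,\dots,y_k)=\E\,\varphi^{(4)}\Bigl(\sum y_iU_i\Bigr)=\frac1{2^ky_1\cdots y_k}\sum_{\epsilon\in\{-1,1\}^k}\epsilon_1\cdots\epsilon_k\,\varphi^{(4-k)}\Bigl(\sum\epsilon_iy_i\Bigr).
\end{equation}
Let $\mathbf y$ list the non-zero coordinates of $a$ other than $a_1$, $a_2$, and $a_j$. Integrating over $U_2$ in \eqref{der} shows that $F'(w)=0$ if and only if
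\begin{equation}\label{stat}
x\,S(x,\mathbf y)=(t+a_2)\,S(t+a_2,\mathbf y).
\end{equation}
In most cases, the left-hand side will be positive and the right-hand side will not. For the latter, note that $t+a_2>p$ and write $\sum y_iU_i$ as $RU$. Then $S(t+a_2,\mathbf y)$ is a positive multiple of $\E[g'(t+a_2-R)/R]$, so
\begin{equation}\label{right}
S(t+a_2,\mathbf y)\le0\qquad\text{whenever}\qquad\sum y_i\le t+a_2-m.
\end{equation}

\begin{lem}\label{left}
The quantity $S(y_1,\dots,y_k)$ is positive in each of these cases:
\begin{enumerate}
\item[(i)] $k=1$ and $y_1\le0.82A$, or $k=2$ and $|y_1-y_2|<m$;
\item[(ii)] $k=3$ and $y_1,y_2,y_3$ are the sides of a non-degenerate triangle, two of which are less than $p$;
\item[(iii)] $k\in\{2,3\}$ and every $y_i$ is at most $p/2$;
\item[(iv)] $k=4$, $y_1,y_2,y_3$ are as in (ii), and $y_4$ is less than the sum of the two largest of them.
\end{enumerate}
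\end{lem}
\begin{proof}
Observe that $S(y_1)=\varphi'''(y_1)/y_1$ and that $S(y_1,y_2)$ has the sign of $g'(|y_1-y_2|)-g'(y_1+y_2)$. The cases $k\le2$ thus follow from Lemma \ref{kernel}. Otherwise, assume that $y_1\ge y_2\ge y_3$, and put $\sigma=y_1+y_2+y_3$ and $\omega_i=\sigma-2y_i$. Note that $\sigma=\omega_1+\omega_2+\omega_3$.

When $k=3$, $S$ has the sign of $\sum g(\omega_i)-g(\sigma)$. In case (ii), the $\omega_i$ are positive and $\omega_1\le y_3<p$, so this is positive because $g(y)/y$ decreases. In case (iii), either (ii) applies or $y_2+y_3\le y_1$. In the latter case, $S$ is an average of positive numbers $S(y_1,r)$ with $r\le p/2$.

In case (iv), $S$ has the sign of $\Gamma=\sum\gamma(\omega_i)-\gamma(\sigma)$, where $\gamma(\omega)=\varphi(\omega-y_4)-\varphi(\omega+y_4)$. By Lemma \ref{kernel},
$$
\varphi(y)=-\frac12\int_0^p(r^2-y^2)_+\Bigl(\frac{g(r)}r\Bigr)'dr
$$
is a mixture with positive weights, so consider $\Gamma$ with $(r^2-y^2)_+$ in place of $\varphi(y)$. If $r\ge y_4$, then $\gamma$ vanishes at $0$, is concave on $[0,r+y_4]$, and vanishes beyond. Hence $\gamma(\omega)/\omega$ is non-increasing and $\Gamma\ge0$. If $r<y_4$, then $\gamma(\omega)=(r^2-(\omega-y_4)^2)_+$. Since $|\omega_3-y_4|<\sigma-y_4$, one has $\gamma(\omega_3)\ge\gamma(\sigma)$ and again $\Gamma\ge0$.

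Finally, $r_0=\min_i|\omega_i-y_4|$ is less than $\sigma-y_4$. It is also at most $\max\{y_3,y_1-y_2,y_2-y_3\}<p$. When $r$ is slightly larger than $r_0$, $\gamma(\sigma)$ vanishes and some $\gamma(\omega_i)$ does not, so $\Gamma>0$.
\end{proof}

These sign conditions leave out some vectors with $a_1=a_2=a_3\le t$. For such a vector, let $Z=\sum_{i\ge4}a_iU_i$ and $v=1-3a_1^2$. If $\sum_{i\ge4}a_i\le3a_1-t$, then the piecewise quadratic expression of the density of $U_1+U_2+U_3$ gives
\begin{equation}\label{three}
16a_1^3f_a(t)=(3a_1-t)^2+\frac v3-3\,\E(Z-x)_+^2.
\end{equation}

\begin{lem}\label{path}
On the arc of the unit vectors $(a_1,a_1,a_1,a_4)$ with $0\le a_4\le a_1$, the minimum of $f_a(t)$ is only attained at an endpoint. It is therefore $\min\{D_3(t),D_4(t)\}$.
\end{lem}
\begin{proof}
At an interior point of the arc, put $\delta=a_4/a_1$, $z=1/a_1=\sqrt{3+\delta^2}$, and $\theta=x/a_4$. Then $t=(1+\theta\delta)/z$, and \eqref{three} reads
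$$
16f_a(t)=C(z)-\tfrac12z\delta^2(1-\theta)_+^3,\qquad\text{where }C(z)=8z-6tz^2+\bigl(t^2+\tfrac13\bigr)z^3.
$$

Consider a stationary point with $\theta<1$. By symmetry, \eqref{stat} holds for the pair $(1,4)$. It reads $g'(a_1-x)=2g'(a_1+x)$, or equivalently
$$
\delta=\frac{-3\theta^3+9\theta-2}{3\theta^3-3\theta^2+9\theta-1}.
$$
The numerator is less than the denominator. Since $0<\delta<1$, $\theta$ thus exceeds the root $\theta_0=0.226\ldots$ of the numerator. Regard $\delta$ and $t$ as functions of $\theta$ on $[\theta_0,1]$. Then $t(\theta_0)=t_2$, $\delta<3\theta$, and $t'$ has the sign of $\delta(3+\delta^2)+(3\theta-\delta)\delta'$, where
$$
\delta'=\frac{9\theta^4-108\theta^3+54\theta^2-12\theta+9}{(3\theta^3-3\theta^2+9\theta-1)^2}.
$$
The last numerator is decreasing and vanishes between $0.58$ and $0.6$. On $[0.58,0.85]$, one has $\delta\ge0.6$ and $\delta'\ge-1$. Hence $t$ is strictly increasing on $[\theta_0,0.85]$. On $[0.85,1]$, one has $\delta\le0.603$. One also has $\theta\delta\ge1/2$ there, as this amounts to $(1-\theta)(6\theta^3+9\theta^2-12\theta+1)\ge0$. So $t>\sqrt{2/3}$ on that interval. Finally, $t(0.8)=0.8160\ldots<\sqrt{2/3}$.

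Assume that $t<\sqrt{2/3}$. Then $C'$ is everywhere positive, so there is no stationary point with $\theta\ge1$. By the above, there is at most one stationary point inside the arc, and none if $t=t_2$. If $t>t_2$, then $\theta>1$ for small $a_4$, so $f_a(t)$ initially increases with $a_4$. An interior minimizer would then be preceded by a second stationary point, which is impossible.

Assume that $t\ge\sqrt{2/3}$. With $\tau=1-t\le0.1836$ and $\zeta=2-z\le0.268$,
$$
C(z)-16D_4(t)=8\tau^3-12\tau^2\zeta+\kappa\zeta^2,\qquad\text{where }\kappa=2-6t\tau-\bigl(t^2+\tfrac13\bigr)\zeta\ge0.833.
$$
This is positive when $\zeta>0$ because $9\tau<2\kappa$, which excludes interior minimizers with $\theta\ge1$. At a stationary point with $\theta<1$, one has $\theta>0.8$ and $0.5<\delta<0.63$. Consequently $\tau\ge0.115$, $\kappa\ge0.9$, and $z\delta^2(1-\theta)^3/2<0.003$. Therefore $16(f_a(t)-D_4(t))>8\tau^3-40\tau^4-0.003>0$.
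\end{proof}

\begin{prop}\label{low}
If $3\le d\le6$ and $a$ minimizes $f_a(t)$ on $K_d$, then $a$ is diagonal or $a_1=t$.
\end{prop}
\begin{proof}
Suppose that $a$ is not diagonal and that $a_1<t$. By Lemma \ref{crit}, $a_1<1/\sqrt2$. After deleting the zero coordinates, one can assume that $a_d>0$, and $d$ is still at least $3$. Equation \eqref{stat} holds for every pair $(1,j)$ such that $a_j<a_1$, and in particular for $(1,d)$. For the pair $(1,3)$, note that $a_3\le p/2$ and that, by \eqref{m}, condition \eqref{right} holds as soon as $\sum y_i\le3a_3/2$.

\smallskip
\emph{Dimension $3$.} The right-hand side of \eqref{stat} vanishes. Since $x\le1-\sqrt{(1-a_1^2)/2}<0.82a_1$, this contradicts Lemma \ref{left}(i).

\smallskip
\emph{Dimension $4$.} If $x>a_3$, use the pair $(1,4)$. As $a_2+a_3\ge\sqrt{1-a_1^2}$, one has $x-a_3\le(\sqrt2-1)a_1<m$. Thus Lemma \ref{left}(i) and \eqref{right} contradict \eqref{stat}. If $x\le a_3<a_1$, then Lemma \ref{left}(iii) and \eqref{right} contradict \eqref{stat} for the pair $(1,3)$. Hence $a_1=a_3$, which Lemma \ref{path} excludes.

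\smallskip
When $d\ge5$, Lemma \ref{crit} gives $a_1<2/3$. It follows that
\begin{equation}\label{tri}
x<a_3+a_4.
\end{equation}
Indeed, $a_2$ and $a_3+a_4$ would otherwise sum to at most $1$ and both be at most $2/3$. This would imply $1-a_1^2\le a_2^2+(a_3+a_4)^2\le5/9$.

\smallskip
\emph{Dimension $5$.} For the pair $(1,5)$, the right-hand side of \eqref{stat} is
$$
-g(t+a_2-a_3-a_4)/(4a_3a_4)\le0.
$$
By \eqref{tri} and Lemma \ref{left}(ii), this forces $x\le a_3-a_4$.

Suppose that $a_3<a_1$ and consider the pair $(1,3)$. By Lemma \ref{left}(iii) and \eqref{right}, $a_4+a_5>t+a_2-m$. This rules out $m\le a_1-a_3$, so $m\le a_1/2$. Now $2a_2\ge t+a_4>t+(t+a_2-a_1/2)/2$, that is, $a_1+6a_2>6t$. Therefore
$$
\sum a_i=a_1+(a_2+a_3-a_4)+(2a_4+a_5)>a_1+t+\tfrac32\bigl(t+a_2-\tfrac{a_1}2\bigr)>4t>\sqrt5,
$$
which is absurd.

Hence $a_1=a_2=a_3$, and \eqref{three} applies. By Lemma \ref{schur}, replacing $a_4$ and $a_5$ by their quadratic mean gives another minimizer with $x\le a_1-a_4$. So assume that $a_4=a_5$. For the pair $(1,5)$, one has $x\le q$, and \eqref{stat} becomes
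$$
g(q-x)=2g(q+x)+g(p-x)>2g(q+x).
$$
By \eqref{g},
$$
\frac{g(q+x)}{g(q)}=\Bigl(1-\frac x{2a_4}\Bigr)^3\Bigl(1+\frac{px}{2a_4q}\Bigr),\qquad
\frac{g(q-x)}{g(q)}=\Bigl(1-\frac xq\Bigr)\Bigl(1+\frac{(2q-x)x}{2a_4q}\Bigr).
$$
If $a_4\ge q$, then $p\ge2q$ and $2(1-x/(2a_4))^3\ge1-x/q$, a contradiction. So $a_4<a_1/2$ and $v<1/7$. This case is completed below.

\smallskip
\emph{Dimension $6$.} It is first shown that the right-hand side of \eqref{stat} is not positive for the pair $(1,6)$. Let $h=t+a_2-a_3\ge t$ and
$$
z_0=|h-a_4-a_5|,\qquad z_1=h-a_4+a_5,\qquad z_2=h+a_4-a_5.
$$
Then $z_0<z_1\le z_2$. By \eqref{S}, and as $\varphi$ is non-increasing on $[0,\infty)$, it suffices to prove that $\varphi(z_0)-\varphi(z_1)\ge2\varphi(z_2)$. One can assume that $z_2<p$. Since $z_2>a_1$, the number $\lambda=p(p-z_2)/(p^2-q^2)$ is at most $1/2$. Using Lemma \ref{kernel} and \eqref{g},
$$
\frac{\varphi(z_0)-\varphi(z_1)}{g(z_2)}\ge\frac{z_1^2-z_0^2}{2z_2}\ge\frac{2a_5(t-a_4)}{z_2},\qquad
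\frac{\varphi(z_2)}{g(z_2)}=\frac{5-4\lambda}{20(1-\lambda)}(p-z_2)\le0.3(p-z_2).
$$
Put $z=t+a_4-a_5$, so that $p/2<t\le z\le z_2$. It is then enough to show that
\begin{equation}\label{six}
0.3\,z(p-z)\le a_5(t-a_4).
\end{equation}
If $a_4\le0.7t$, this follows from $z(p-z)\le t(p-t)\le ta_5$. Otherwise, write $a_4=\mu t$ and $p-z=\nu t$. From $p\le t+a_5$, one obtains $a_5\ge(\mu+\nu)t/2$. From $\sum a_i\le\sqrt6\le4.25t$, one obtains $\nu\le3.25-4\mu$. Thus \eqref{six} follows from the positivity of
$$
(\mu+\nu)(1-\mu)-0.3\,\nu(2+\mu-\nu).
$$
In the considered range, this expression decreases with $\nu$. At $\nu=3.25-4\mu$, it is $9\mu^2-12.625\mu+4.46875$, which has no real root. This proves \eqref{six}.

By \eqref{tri} and Lemma \ref{left}(iv), neither $(a_3,a_4,a_5)$ nor $(x,a_3,a_4)$ is a non-degenerate triangle. Hence $a_4+a_5\le a_3$ and $x\le a_3-a_4$. Suppose that $a_3<a_1$ and use the pair $(1,3)$. Then $S(x,a_4,a_5,a_6)$ is an average of numbers $S(x,a_4,r)$ with $r\le a_3$, which are positive by Lemma \ref{left}(iii). As $a_4+a_5+a_6\le3a_3/2$, \eqref{right} contradicts \eqref{stat}.

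So $a_1=a_2=a_3$, and \eqref{three} applies. Moreover, $v\le0.22$. Indeed, otherwise $a_1^2<0.26$ and $a_4\le2a_1-t<0.87a_1$, whence $v\le a_4^2+2\min\{a_4,a_1-a_4\}^2<0.8a_1^2<0.22$.

\smallskip
\emph{The two remaining cases.} Let $\xi=x/\sqrt v$. When $Z$ has $k$ equal coefficients, $\E(Z-x)_+^2=v\Lambda_k/6$, where
$$
\Lambda_1=(1-\xi)_+^3,\qquad\Lambda_2=\Bigl(1-\frac\xi{\sqrt2}\Bigr)_+^4,\qquad\Lambda_3=\frac{(3-\sqrt3\xi)_+^5-3(1-\sqrt3\xi)_+^5}{240}.
$$
These satisfy $\Lambda_2-\Lambda_1\le0.05$ and $\Lambda_3-\Lambda_1\le0.06$, the maxima being near $\xi=0.47$ and $\xi=0.5$. Compare \eqref{three} at $a$ and at $(a_1,a_1,a_1,\sqrt v)$. By Lemmas \ref{schur} and \ref{path},
$$
f_a(t)\ge\min\{D_3(t),D_4(t)\}-\frac{v(\Lambda_{d-3}-\Lambda_1)}{32a_1^3}.
$$
The last fraction is less than $0.0015$ when $d=5$ and $v<1/7$. It is less than $0.0032$ when $d=6$ and $v\le0.22$. By Proposition \ref{gap}, $f_a(t)>D_d(t)$, which contradicts minimality.
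\end{proof}

\section{High dimensional hypercubes}\label{s6}

The estimates of this section involve the spherical Bessel function
$$
j_4(z)=z^4\Bigl(\frac1z\frac d{dz}\Bigr)^4\sinc z.
$$
The maxima of $|j_4(z)|$ and $|j_4(z)|/z^2$ are $0.2015\ldots$ and $0.00791\ldots$, attained near $5.65$ and $4.33$. In addition,
\begin{equation}\label{bessel}
\int_0^\infty\frac{|j_4(z)|}z\,dz\le0.236\qquad\text{and}\qquad\int_0^\infty\frac{|j_4(z)|}{z^2}\,dz\le0.043.
\end{equation}
To see this, note that $-j_4/z$ is the derivative of $J=j_3/z+2j_2/z^2$, and that $J(0)=2/15$. At a positive zero $z$ of $j_4$, one has $j_2=7j_3/z$ and $|j_3|=|j_4'|\le1/z$, so $|J|\le z^{-2}+14z^{-4}$. These zeros are more than $\pi$ apart, and the first three exceed $8.18$, $11.7$, and $15$. The values of $|J|$ thus sum to at most $0.02612$ over the first two zeros and $0.02518$ over the others. This gives the first bound. Since $j_4/z^2$ has integral $\pi/96$, bounding its negative arches gives the second.

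The next lemma is the approximate form of Hoeffding's argument announced in the introduction. When $w'=0$, the quantity it bounds is a multiple of the error in Simpson's rule for the integral in \eqref{rot}.

\begin{lem}\label{merge}
Let $d\ge7$ and let $a$ be a non-diagonal unit vector with $a_d>0$ and $a_1\le2/3$. Take $B=a_d$, and take $A=a_2$ if $a_2>a_d$ and $A=a_1$ otherwise. If $F'(w)=0$, then $|F(w')-F(w)|<\eta_d$ for every $w'$ in $[0,w]$.
\end{lem}
\begin{proof}
For a fixed $u$, let $\Phi(w)=\sinc(Au)\sinc(Bu)=\E\sinc(u\sqrt{s+wU})$. Denote
$$
\mathcal R(u)=\Phi(w')-\Phi(w)-(w'^2-w^2)\frac{\Phi'(w)}{2w}.
$$
Let $\psi$ be the characteristic function of $X$. Since $F'(w)=0$, \eqref{fourier} gives
$$
|F(w')-F(w)|\le\Delta:=\frac1\pi\int_0^\infty|\psi(u)\mathcal R(u)|\,du.
$$

Observe that $\mathcal R$ is a Taylor remainder with respect to $w^2$. For a smooth function $h$, integration by parts shows that the second derivative of $\E h(s+wU)$ with respect to $w^2$ is $\E h^{(4)}(s+wN)/60$, where $N$ has density $\frac{15}{16}(1-y^2)_+^2$. Let $\vartheta\ge0$ be independent of $N$, with $\vartheta^4$ uniform on $[0,1]$, and put $r^2=s+w\vartheta N$. The fourth derivative of $y\mapsto\sinc(u\sqrt y)$ at $r^2$ is $u^4j_4(ru)/(16r^4)$. The integral form of the remainder therefore yields
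\begin{equation}\label{R}
|\mathcal R(u)|\le\frac{(ABu)^4}{120}\,\E\frac{|j_4(ru)|}{r^4}.
\end{equation}

The variable $N$ is a coordinate of a uniform point of the unit sphere of $\mathbb{R}^7$. Given $\vartheta$, $r$ is thus distributed as the length of a sum of two independent, uniformly oriented vectors of $\mathbb{R}^7$, the longer of which has length at least $A$. Newton's theorem on the potential of a sphere gives $\E r^{-5}\le A^{-5}$. Hence
\begin{equation}\label{newton}
\E r^{-k}\le A^{-k}\qquad(0\le k\le5).
\end{equation}

When $Bu\ge\pi$, one has $-0.2173\le\Phi(w')\le0.1284$ and $-0.028\le\Phi(w)\le0.048$. Expressing $\Phi'$ as in \eqref{rot} then gives a second bound:
\begin{equation}\label{far}
|\mathcal R(u)|\le0.46\qquad(Bu\ge\pi).
\end{equation}

Finally, the bound $\sinc z\le(1-z^2/15)^{5/2}$ from \eqref{sinc} and Euler's beta integral show that, for $k\ge4$,
\begin{equation}\label{beta}
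\begin{gathered}
\int_0^\pi z^3\sinc^kz\,dz\le\frac{18}{(k+0.4)(k+0.8)},\qquad
\int_0^\pi z^6\sinc^kz\,dz\le\frac{879.2}{(k+0.8)^{7/2}},\\
\sup_{z>0}z^4|\sinc z|^k\le\frac{19.5}{k(k+0.8)}.
\end{gathered}
\end{equation}
Four cases are now distinguished.

\smallskip
\emph{Case 1: $A=a_1$.} Here $\psi(u)=\sinc^{d-2}(Bu)$, $A^2\le4/9$, and $B^2\ge5/(9(d-1))$. Use \eqref{R} with $|j_4(z)|\le0.008z^2$ when $Bu\le\pi$, and \eqref{far} otherwise. By \eqref{tau}, \eqref{newton}, and \eqref{beta},
$$
\Delta\le\frac{0.008A^2}{120\pi B^3}\frac{879.2}{(d-1.2)^{7/2}}+\frac{0.46\,\tau_{d-2}}{\pi B}\le\frac{0.0201}{(d-1.4)^2}+0.00061\cdot0.2173^{d-6}\sqrt{d-1}.
$$
This is less than $0.000966$ when $d=7$ and $0.000538$ when $d=8$. When $d\ge9$, the second term is less than $0.0009/(d-2)^2$. In all cases, $\Delta<\eta_d$.

\smallskip
\emph{Case 2: $A=a_2$ and $d=7$.} Put $\rho=B^2/A^2$ and $y=1-A^2-5B^2$. Since $y\ge a_1^2\ge A^2$, one has $y\ge1/(2+5\rho)$. The five coefficients of $X$ are at least $B$, so their product is at least $B^4\sqrt y$. Thus $|\psi(u)|\le1/(B^4\sqrt y\,u^5)$ and, by \eqref{bessel} and \eqref{R},
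$$
\Delta\le\frac{0.236}{120\pi}\frac{\sqrt{2+5\rho}}{(1+\rho)^2}\,\E(1+\theta\vartheta N)^{-2},\qquad\text{where }\theta^2=\frac{w^2}{s^2}=\frac{4\rho}{(1+\rho)^2}.
$$
The density of $\vartheta N$ is $\frac54(1-|z|)_+^3(1+3|z|)$. The expectation is therefore a power series $1+\frac27\theta^2+\cdots$ in $\theta^2$ with positive coefficients, and its value at $\theta=1$ is $60\log2-40<1.59$. It is consequently at most $1+\frac27\theta^2+0.31\theta^4\le1.07(1+\rho)$. As $\sqrt{2+5\rho}\le1.444(1+\rho)$, one obtains $\Delta<0.000968<\eta_7$.

\smallskip
\emph{Case 3: $A=a_2$, $d\ge8$, and $a_1\ge0.6$.} Let $\bar{\mathcal R}(z)$ be $0.202z^4/120$ for $z<\pi$ and $0.46$ for $z\ge\pi$. This function is non-decreasing, and $|\mathcal R(u)|\le\bar{\mathcal R}(Bu)\le\bar{\mathcal R}(a_iu)$ for every $i$. Bound $|\sinc(a_1u)|$ by $1/(a_1u)$, and apply H\"older's inequality with equal exponents to the other $d-3$ factors of $\psi$. This gives
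$$
\Delta\le\frac1{\pi a_1}\int_0^\infty\bar{\mathcal R}(z)|\sinc z|^{d-3}\frac{dz}z\le\frac{0.0161}{(d-2.6)(d-2.2)}+0.078\,\tau_{d-3}<\eta_d.
$$

\smallskip
\emph{Case 4: $A=a_2$, $d\ge8$, and $a_1\le0.6$.} First note that every vector $z$ satisfies
\begin{equation}\label{group}
\|z\|\prod|\sinc z_i|\le1.051.
\end{equation}
If all the $|z_i|$ are at most $\pi$, this follows from \eqref{sinc}. If $|z_1|>\pi$, it follows from $|\sinc z_1|\le1/|z_1|$ and $\sinc^2z_i\le1/(1+z_i^2/3)$.

Let $j=\lfloor(d-2)/5\rfloor$ and $k=d-3-j\ge4$. The squares of $a_3,\dots,a_{j+2}$ sum to at least $0.28j/(d-2)$. Apply \eqref{group} to the corresponding factors of $\psi$, and bound $|\sinc(a_1u)|$ by $1/(Au)$. The product of $(Bu)^4$ with the remaining $k$ factors is at most the supremum in \eqref{beta}. By \eqref{bessel}, \eqref{R}, and \eqref{newton},
$$
\Delta\le\frac{0.043\cdot1.051}{120\pi}\sqrt{\frac{d-2}{0.28j}}\,\frac{19.5}{k(k+0.8)}\le\frac{0.00442}{k(k+0.8)}\sqrt{\frac{d-2}j}.
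$$
This is less than $\eta_d$ when $8\le d\le11$, by direct evaluation. When $d\ge12$, the ratio $\theta=j/(d-2)$ lies in $[1/7,1/5]$ and $k(k+0.8)\ge(d-2)^2(1-4\theta/3)^2$. Since $\sqrt\theta(1-4\theta/3)^2\ge0.24$, one has $\Delta<\eta_d$ again.
\end{proof}

The induction cannot be run on the whole sphere, because the minimum does not decrease with $d$ when it is equal to $D_2(t)$. It is run on $K_d$ instead, with the lower bounds
$$
L_d(t)=\min\Bigl\{D_d(t),\ D_2(t)+\sum_{n>d}\eta_n\Bigr\}\qquad(d\ge6).
$$
By Proposition \ref{gap} and Lemma \ref{b}, $L_{d-1}\ge L_d+\eta_d$ for $d\ge7$, and $b>L_6$ on $[t_2,1]$.

\begin{prop}\label{high}
Let $t_2\le t\le1$ and $d\ge6$. Every $a$ in $K_d$ satisfies $f_a(t)\ge L_d(t)$, and equality can only hold if $a$ is diagonal.
\end{prop}
\begin{proof}
When $d=6$, this follows from Propositions \ref{gap} and \ref{low}, together with \eqref{bdry}. Let $d\ge7$ and assume that the statement holds in dimension $d-1$. The diagonal vectors of $K_d$ satisfy the inequality; for order $2$, note that $t\ge1/\sqrt2$ and so $D_2(t)>D_3(t)$. Suppose that a non-diagonal minimizer $a$ on $K_d$ satisfies $f_a(t)\le L_d(t)$.

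By induction, $a_d>0$. By \eqref{bdry}, $a_1<t$, and then Lemma \ref{crit} gives $a_1<2/3$. Choose $A$ and $B$ as in Lemma \ref{merge}. By minimality, $F'(w)=0$. Decrease $w$ until $B$ reaches $0$ or $A$ reaches $t$, and call $a'$ the resulting vector. By induction in the first case and by \eqref{bdry} in the second, $f_{a'}(t)\ge L_{d-1}(t)$. However, Lemma \ref{merge} gives
$$
f_{a'}(t)<f_a(t)+\eta_d\le L_{d-1}(t),
$$
a contradiction.
\end{proof}

The statements of the introduction can now be established.

\begin{proof}[Proof of Theorems \ref{main} and \ref{value} and of Corollary \ref{free}]
Let $d=2$. If $a$ is not diagonal, then $f_a(t)$ is either $1/(2a_1)>D_1(t)$ or the left-hand side of \eqref{plane}, which exceeds $D_2(t)$. Assume from now on that $d\ge3$.

Let $t\ge t_2$ and let $a$ be a minimizer. If $a_1\ge t$, then $a$ is diagonal by Proposition \ref{large}(ii). If $a_1<t$, then $a$ is a minimizer on $K_d$. It is diagonal by Proposition \ref{low} when $d\le6$, and by Proposition \ref{high} otherwise, since $L_d\ge\min\{D_2,D_d\}$. When $d\ge5$, Proposition \ref{gap} excludes the orders from $3$ to $d-1$.

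Let $t\le t_2$ and let $a$ be a unit vector that is not diagonal of order $1$ or $2$. It suffices to show that $f_a(t)>\min\{D_1(t),D_2(t)\}$. If $t\le t_1$, then $f_a(t)\ge f_a(t_1)>1/2$ by Proposition \ref{large}. If $t\ge t_1$ and $a_1\ge\max\{t,0.45\}$, the same proposition gives $f_a(t)>D_2(t)$.

In the remaining case, $a_1\le t_2$. On $[t_2,1]$, the sequence $(D_n)_{n\ge5}$ is decreasing, and its limit is $\sqrt{3/(2\pi)}e^{-3t^2/2}$ by the local central limit theorem. At $t_2$, this limit is $0.4191\ldots$, whereas $D_2(t_2)=0.4184\ldots$ Proposition \ref{high}, applied in dimension $\max\{d,6\}$, therefore gives $f_a(t_2)>D_2(t_2)=\ell(t_2)$. If $a_1\le0.45$, then also $f_a(t_1)>\ell(t_1)$ by Proposition \ref{large}(i). If $0.45\le a_1<t$, then $f_a(a_1)>\ell(a_1)$ by \eqref{bdry} and Lemma \ref{b}. As $f_a/\ell$ is log-concave, $f_a(t)>\ell(t)\ge D_2(t)$ in both cases.

This proves the two theorems. The corollary follows from Theorem \ref{value} and from the convergence just mentioned.
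\end{proof}

\begin{thebibliography}{99}

\bibitem{Amb} Gergely Ambrus, \textsl{Critical central sections of the cube}, Proceedings of the American Mathematical Society \textbf{150} (2022), 4463--4474.

\bibitem{Ball} Keith Ball, \textsl{Cube slicing in $\mathbb{R}^n$}, Proceedings of the American Mathematical Society \textbf{97} (1986), 465--473.

\bibitem{BFG} Ferenc \'A. Bartha, Ferenc Fodor, and Bernardo Gonz\'alez Merino, \textsl{Central diagonal sections of the $n$-cube}, International Mathematics Research Notices (2021), 2861--2881.

\bibitem{BK} Franck Barthe and Alexander Koldobsky, \textsl{Extremal slabs in the cube and the Laplace transform}, Advances in Mathematics \textbf{174} (2003), 89--114.

\bibitem{BDLM} Marie-Charlotte Brandenburg, Jes\'us A. De Loera, Yu Luo, and Chiara Meroni, \textsl{Critical moments of slices and slabs of the cube (and other polyhedral norms)}, arXiv:2603.25643.

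\bibitem{ENT} Alexandros Eskenazis, Piotr Nayar, and Tomasz Tkocz, \textsl{Sharp comparison of moments and the log-concave moment problem}, Advances in Mathematics \textbf{334} (2018), 389--416.

\bibitem{Had} Hugo Hadwiger, \textsl{Gitterperiodische Punktmengen und Isoperimetrie}, Monatshefte f\"ur Mathematik \textbf{76} (1972), 410--418.

\bibitem{HTW} Xinjie He, Tomasz Tkocz, and Katarzyna Wyczesany, \textsl{A sharp Gaussian tail bound for sums of uniforms}, arXiv:2305.06235.

\bibitem{Hen} Douglas Hensley, \textsl{Slicing the cube in $\mathbb{R}^n$ and probability}, Proceedings of the American Mathematical Society \textbf{73} (1979), 95--100.

\bibitem{Hoe} Wassily Hoeffding, \textsl{On the distribution of the number of successes in independent trials}, Annals of Mathematical Statistics \textbf{27} (1956), 713--721.

\bibitem{KK} Hermann K\"onig and Alexander Koldobsky, \textsl{Volumes of low-dimensional slabs and sections in the cube}, Advances in Applied Mathematics \textbf{47} (2011), 894--907.

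\bibitem{KR} Hermann K\"onig and Mark Rudelson, \textsl{On the volume of non-central sections of a cube}, Advances in Mathematics \textbf{360} (2020), 106929.

\bibitem{LO} Rafa{\l} Lata{\l}a and Krzysztof Oleszkiewicz, \textsl{A note on sums of independent uniformly distributed random variables}, Colloquium Mathematicum \textbf{68} (1995), 197--206.

\bibitem{MTW} James Melbourne, Tomasz Tkocz, and Katarzyna Wyczesany, \textsl{A R\'enyi entropy interpretation of anti-concentration and noncentral sections of convex bodies}, arXiv:2406.04200.

\bibitem{MSZZ} James Moody, Corey Stone, David Zach, and Artem Zvavitch, \textsl{A remark on extremal non-central sections of the unit cube}, Asymptotic geometric analysis, Fields Institute Communications, vol.~68, Springer, 2013, pp.~211--228.

\bibitem{PouS} Lionel Pournin, \textsl{Shallow sections of the hypercube}, Israel Journal of Mathematics \textbf{255} (2023), 685--704.

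\bibitem{PouL} Lionel Pournin, \textsl{Local extrema for hypercube sections}, arXiv:2203.15054.

\bibitem{PouD} Lionel Pournin, \textsl{Deep sections of the hypercube}, arXiv:2407.04637.

\end{thebibliography}
\end{document}
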